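# Likelihood theory for Poisson cluster processes: local asymptotic normality and efficiency in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe one realization of a stationary Poisson cluster process in a growing window of $\mathbb R^d$, without parents or cluster labels. We prove that the exact likelihood is locally asymptotically normal, in every dimension and however strongly the clusters overlap. In smooth identifiable models, the maximum likelihood estimator is consistent, asymptotically normal and efficient, and the Wilks and Bernstein–von Mises theorems hold. We verify all hypotheses for Thomas and Cauchy cluster processes, noisy and binned Hawkes processes, Boolean models, and the Shiotani–Yoshida lead-lag model with Poisson or Hawkes noise.

## 1. Introduction

The likelihood of a Neyman–Scott process is a sum over all ways of grouping the observed points into clusters. Asymptotic theory has therefore been developed for substitutes.

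- Guan [G] and Prokešová and Jensen [PJ] proved asymptotic normality of second-order composite and Palm likelihood estimators.
- Shiotani and Yoshida [SY] extended this to a noisy bivariate model with unbounded gamma kernels. They estimate five parameters of the cross-correlation function, and leave the asymptotic variance and a lead-lag test to future work. Shiotani, Hayashi and Koike [SHK] obtained nearly minimax rates for the peak of that function.
- For binned or noisy Hawkes processes there are spectral estimators [CL, BCMS]. The spectrum does not identify the noisy exponential model [BCMS, Proposition 3.2].
- For Boolean models there are asymptotically normal moment estimators [MS].

None of these results gives the smallest attainable variance. The exact likelihood is used in practice through Monte Carlo methods [MW, HS, CKS], but its quadratic approximation is taken as an assumption, as in [CKS, §2.3].

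Likelihood asymptotics are known for fully observed Poisson and Hawkes processes [LL, O, DR], for independent compound Poisson observations [NS], and for hidden Markov chains [BRR]. The last theory needs the conditional law of the hidden variables to forget distant information, which can fail in spatial models [RvH].

Local asymptotic normality (LAN) also does not automatically survive a loss of information; see [LY] for sufficient conditions. For example, take independent signs $\xi_1,\dots,\xi_n$ with mean $\theta$ and observe only the products $\xi_j\xi_{j+1}$. The likelihood ratio of $u/\sqrt n$ against $0$ then converges in law to $e^{-u^2/2}\cosh(uZ)$, with $Z$ standard normal.

**What is new.** We show that LAN does survive the superposition of Poisson clusters (Theorem 1), and we derive the asymptotics of the exact maximum likelihood estimator (MLE) and of the posterior (Theorems 2 and 3). To my knowledge, neither LAN nor asymptotic normality of the MLE was known even for the Thomas process.

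The proof makes no assumption about the conditional law of the clusters. It has three steps.

1. An orthogonality argument shows that the score is close to a sum of local statistics.
2. Increasing the cluster intensity amounts to adding independent clusters. The Stam–Blachman identity [St, Bl] then gives LAN in increasing directions.
3. The likelihood ratio is an entire function of the direction, so analytic continuation gives LAN in all directions.

## 2. Setting and results

### The model

Let $\mathsf V$ be a standard Borel space with a measurable, associative and commutative operation $\oplus$ that has a neutral element $0$. Let $M$ be a standard Borel space of marks. Each $m\in M$ determines measurably a finite set $A(m)\subset\mathbb Z^d$ containing the origin, and a *cluster* $\gamma_m:\mathbb Z^d\to\mathsf V$ that vanishes off $A(m)$.

Let $Q$ be a finite measure on $M$ with $\int|A|\,dQ<\infty$. Let $\eta$ be a Poisson process on $\mathbb Z^d\times M$ with intensity $\nu=\text{counting}\otimes Q$, and set
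$$X(y)=\bigoplus_{(z,m)\in\eta}\gamma_m(y-z),\qquad y\in\mathbb Z^d .$$

For *point processes*, $\mathsf V$ consists of the finite, possibly multitype, counting measures on $[0,1)^d$, and $\oplus$ is addition. Then $X(y)$ is the pattern in the cell $y+[0,1)^d$. A mark records the position of a parent in its cell and the displacements of its offspring. Poisson noise consists of one-point clusters.

We observe the restriction $X_{W_n}$, whose law is denoted by $P_Q^n$. The windows $W_n\subset\mathbb Z^d$ are finite, $v_n=|W_n|$, and
$$|W_n\triangle(W_n+y)|=o(v_n)\quad\text{for every }y\in\mathbb Z^d .$$

For finite $B$, the restriction $X_B$ depends only on the points of $\eta$ in
$$H(B)=\{(z,m):z\in B-A(m)\}.$$
Put $H_n=H(W_n)$ and $w_n(m)=|W_n-A(m)|/v_n$. Then $1\le w_n\le|A|$ and $w_n\to1$ pointwise. We regard functions on $M$ as functions on $\mathbb Z^d\times M$, so that $\int_{H_n}\varphi\,d\nu=v_n\int\varphi\, w_n\,dQ$.

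Our only dependence assumption is the following.

**(C)** $\int|A|^2dQ<\infty$, and for some $a<\infty$,
$$\sup_n\ v_n\int_{\{w_n>a\}}w_n^2\,dQ<\infty .$$

It holds whenever $|A|$ is bounded. Lemma 6 verifies it for displacements with any polynomial tail.

### Local asymptotic normality

Let $\mathcal S=L^2(|A|\,Q)$, with norm $\|\cdot\|_*$. For $s\in\mathcal S$ define the complete and observed scores
$$S_n(s)=v_n^{-1/2}\int_{H_n}s\,d(\eta-\nu),\qquad \Delta_n(s)=\mathbb E[S_n(s)\mid X_{W_n}].$$

A *local function* is a bounded measurable function $f$ of $X_B$, for some finite $B$. Write $f_z$ for its translate, a function of $X_{B+z}$. With $D_xF=F(\eta+\delta_x)-F(\eta)$, put
$$\Gamma(f,g)=\sum_z\operatorname{Cov}(f,g_z),\qquad b(f,s)=\int\mathbb E[D_xf]\,s(x)\,\nu(dx),$$
$$I(s)=\sup_{f\text{ local}}\{2b(f,s)-\Gamma(f,f)\}.$$

**Theorem 1.** Assume (C) and let $s\in\mathcal S$.

(a) $\mathbb E\Delta_n(s)^2\to I(s)$ and $\Delta_n(s)\Rightarrow N(0,I(s))$.

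(b) Let $Q_n$ be finite measures such that
$$\int|A|\Big(\sqrt{v_n}\big(\sqrt{dQ_n}-\sqrt{dQ}\big)-\tfrac12s\sqrt{dQ}\Big)^2\to0. \tag{1}$$
Then, under $P^n_Q$,
$$\log\frac{dP^n_{Q_n}}{dP^n_Q}=\Delta_n(s)-\tfrac12I(s)+o_P(1).$$

### Parametric models

Let $\Theta\subset\mathbb R^p$ be a compact box, with the true value $\theta_0$ in its interior. Let $Q_\theta=q_\theta\lambda$ for a $\sigma$-finite measure $\lambda$, and put $Q=Q_{\theta_0}$. We assume:

**(R)** For each $m$, the map $\theta\mapsto q_\theta(m)$ is positive and $C^1$. With $s_\theta=\nabla_\theta\log q_\theta$, we have $\sup_\theta\int(|A|+|s_\theta|)^k\,dQ_\theta<\infty$ for every $k$.

**(I)** For $\theta\ne\theta_0$, the laws of $X$ under $\theta$ and $\theta_0$ differ. The symmetric matrix $J$ defined by $h^\top Jh=I(h\cdot s_{\theta_0})$ is nonsingular.

Under (R) the likelihood has a version that is continuous in $\theta$ (Section 6). Let $\hat\theta_n$ be any measurable global maximizer.

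**Theorem 2.** Assume (C), (R) and (I), and let $\Delta_n=\Delta_n(s_{\theta_0})\in\mathbb R^p$.

(a) *Efficiency.* We have
$$\sqrt{v_n}(\hat\theta_n-\theta_0)=J^{-1}\Delta_n+o_P(1)\Rightarrow N(0,J^{-1}),$$
with convergence of all moments. The MLE is regular. The limit law of every regular estimator is a convolution of $N(0,J^{-1})$ with another law.

(b) *Wilks.* Let $\Psi:\Theta\to\mathbb R^r$ be $C^1$, with $\Psi(\theta_0)=0$ and $\Psi'(\theta_0)$ of rank $r$. Twice the log-likelihood ratio for the hypothesis $\Psi=0$ converges in law to $\chi^2_r$.

(c) *Bernstein–von Mises.* Take a continuous prior density that is positive at $\theta_0$. The posterior law of $\sqrt{v_n}(\theta-\hat\theta_n)$ converges to $N(0,J^{-1})$ in total variation, in probability. Its mean and covariance also converge in probability.

**Theorem 3.** Suppose $(\operatorname{diam}W_n)^d=O(v_n)$. In each model below, let $\Theta$ be any compact box of positive parameters. Then (C), (R) and (I) hold at every interior point.

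1. *Thomas and Cauchy cluster processes in $\mathbb R^d$.* Parents have intensity $\kappa$ and Poisson$(\sigma)$ offspring. Displacements are isotropic Gaussian or Cauchy with scale $\omega$. Poisson noise of unknown intensity $\beta$ may be added.
2. *Stationary Hawkes processes* with baseline $\kappa$ and kernel $\sigma le^{-lt}$, where $\sigma<1$. Poisson noise of unknown intensity $\beta$ may be added. The data are either the event times or the counts in unit bins.
3. *The bivariate gamma model of* [SY]. Parents on $\mathbb R$ have intensity $\kappa$. Each has Poisson$(\sigma_i)$ offspring of type $i=1,2$, with Gamma$(\alpha_i,l_i)$ delays. Each component may carry independent noise with unknown parameters: Poisson, exponential Hawkes, or their sum.
4. *Boolean models in $\mathbb R^d$, $d\ge2$.* Balls have intensity $\kappa$ and Gamma$(\alpha,l)$ radii. Only their union is observed.

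In model 3 all shapes $\alpha_i>0$ are allowed, including those for which the cross-correlation is unbounded. With Poisson noise, the MLE estimates all nine parameters efficiently. Theorem 2(b) gives a $\chi^2_1$ test of equal mean delays, $\alpha_1/l_1=\alpha_2/l_2$, which is the lead-lag comparison proposed in [SY]. In model 2 with noise, the MLE efficiently estimates four parameters that the spectrum cannot identify.

## 3. Poisson tools

From now on $v=v_n$ and $W=W_n$. Let $F,G$ be bounded functions of the restriction of $\eta$ to $H(B)$. The Mecke equation [LP, Chapter 4] gives
$$\mathbb E\Big[F\int_{H(B)}s\,d(\eta-\nu)\Big]=\int\mathbb E[D_xF]\,s(x)\,\nu(dx). \tag{2}$$
Let $\eta_{(t)}$ be obtained by keeping each point of $\eta$ independently with probability $t$. The covariance identity [LP, Chapter 20] states that
$$\operatorname{Cov}(F,G)=\int\!\!\int_0^1\mathbb E\big[\mathbb E(D_xF\mid\eta_{(t)})\,\mathbb E(D_xG\mid\eta_{(t)})\big]\,dt\,\nu(dx). \tag{3}$$
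Define $\rho_F\ge0$ by $\rho_F(x)^2=\int_0^1\mathbb E[\mathbb E(D_xF\mid\eta_{(t)})^2]\,dt$. Then
$$\int\rho_F^2\,d\nu=\operatorname{Var}F,\qquad|\operatorname{Cov}(F,G)|\le\int\rho_F\rho_G\,d\nu,\qquad\rho_F\le2\|F\|_\infty1_{H(B)}. \tag{4}$$

For a local function $f$ of $X_B$ we have $\rho_{f_z}(y,m)=\rho_f(y-z,m)$. Put
$$\bar\rho_f(m)=\sum_y\rho_f(y,m)\le2\|f\|_\infty|B-A(m)|.$$
By (4) and (C), for local $f$ and $g$,
$$\sum_z|\operatorname{Cov}(f,g_z)|\le\int\bar\rho_f\,\bar\rho_g\,dQ<\infty. \tag{5}$$

Let $W^\circ=\{z:B+z\subset W\}$, so that $|W^\circ|/v\to1$. Define the observable statistic
$$T_n(f)=v^{-1/2}\sum_{z\in W^\circ}(f_z-\mathbb Ef).$$
By (5) and (2),
$$\mathbb ET_n(f)^2\to\Gamma(f,f),\qquad\mathbb E[T_n(f)\Delta_n(s)]=\mathbb E[T_n(f)S_n(s)]\to b(f,s). \tag{6}$$
In particular the symmetric form $\Gamma$ is positive semidefinite, and
$$\|\Delta_n(s)-T_n(f)\|_2^2=\mathbb E\Delta_n(s)^2-\{2b(f,s)-\Gamma(f,f)\}+o(1). \tag{7}$$
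Since $\|\Delta_n(s)\|_2\le\|S_n(s)\|_2\le\|s\|_*$, it follows that
$$0\le I(s)\le\liminf_n\mathbb E\Delta_n(s)^2\le\|s\|_*^2. \tag{8}$$
Rescaling $f$ shows that $\sqrt{I(s)}=\sup\{|b(f,s)|:\Gamma(f,f)\le1\}$. Thus $\sqrt I$ is a continuous seminorm on $\mathcal S$, and $I(s)=0$ exactly when $b(f,s)=0$ for all local $f$.

## 4. The score is close to a sum of local statistics

The first lemma controls arbitrary functions of the whole window. Part (a) is in the spirit of the variance drop lemma [MB].

**Lemma 4.** Assume (C). Uniformly over functions $g$ of $X_{W_n}$ with $|g|\le1$:

(a) $\Gamma(g,g)\le\int\bar\rho_g^2\,dQ\le Cv$.

(b) For each fixed local $f$, $\ \Gamma(g,f)=\sqrt v\,\mathbb E[g\,T_n(f)]+o(\sqrt v)$.

*Proof.* (a) The function $\rho_g(\cdot,m)$ is bounded by $2$ and supported on at most $vw_n(m)$ sites. Use Cauchy–Schwarz when $w_n\le a$, and the pointwise bound otherwise:
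$$\int\bar\rho_g^2\,dQ\le av\int\rho_g^2\,d\nu+4v^2\int_{\{w_n>a\}}w_n^2\,dQ\le Cv .$$

(b) The difference is $\sum_{z\notin W^\circ}\operatorname{Cov}(g,f_z)$. Its absolute value is at most
$$\int\sum_y\rho_g(y,m)\sum_{z\notin W^\circ}\rho_f(y-z,m)\,Q(dm).$$
Let $M_k=\{m:A(m)\subset[-k,k]^d\}$. By (a), the marks outside $M_k$ contribute at most
$$(Cv)^{1/2}\Big(\int_{M_k^c}\bar\rho_f^2\,dQ\Big)^{1/2}.$$
For $m\in M_k$, the inner sum is at most a constant $C_k$. Moreover, a site $y$ contributes only if it lies within a bounded distance, depending on $k$ and $B$, of both $W$ and its complement. There are $o(v)$ such sites. By Cauchy–Schwarz and $\int\rho_g^2\,d\nu\le1$, the marks in $M_k$ contribute $o(\sqrt v)$. Divide by $\sqrt v$, let $n\to\infty$, and then let $k\to\infty$. ∎

Call $f$ *$\varepsilon$-optimal* for $s$ if $2b(f,s)-\Gamma(f,f)\ge I(s)-\varepsilon^2$.

**Proposition 5.** Under (C), $\mathbb E\Delta_n(s)^2\to I(s)$ for all $s\in\mathcal S$. In particular $I$ is a quadratic form. If $f$ is $\varepsilon$-optimal, then
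$$\limsup_n\|\Delta_n(s)-T_n(f)\|_2\le\varepsilon,\qquad|b(f,s)-I(s)|\le\varepsilon\sqrt{I(s)}. \tag{9}$$

*Proof.* Both $\|\Delta_n(s)\|_2$ and $\sqrt{I(s)}$ are 1-Lipschitz on $\mathcal S$. So it suffices to prove the limit for bounded $s$. Let $f$ be $\varepsilon$-optimal, with $\varepsilon\le1$. Write $\Delta_n=\Delta_n(s)$, $T_n=T_n(f)$ and $R_n=\Delta_n-T_n$. Constants below do not depend on $n$, $\varepsilon$ or $f$.

For local $g$ and real $t$, insert $f+tg$ in the definition of $I$. This gives
$$2t\{b(g,s)-\Gamma(g,f)\}-t^2\Gamma(g,g)\le\varepsilon^2 .$$
Optimizing over $t$ yields
$$|b(g,s)-\Gamma(g,f)|\le\varepsilon\sqrt{\Gamma(g,g)}. \tag{10}$$

Take $g=\operatorname{sign}R_n$, which is a function of $X_W$. By (2), $b(g,s)=\sqrt v\,\mathbb E[g\Delta_n]$. Lemma 4 and (10) therefore give
$$\|R_n\|_1\le C\varepsilon+o(1).$$

By (7), $\limsup\|R_n\|_2\le C$, and hence $\Gamma(f,f)\le C$. Taking $g=f$ in (10) gives
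$$b(f,s)=\{2b(f,s)-\Gamma(f,f)\}+\{\Gamma(f,f)-b(f,s)\}\le I(s)+C\varepsilon.$$
Since $s$ is bounded, $\|\Delta_n\|_4\le\|S_n(s)\|_4\le C$. By Hölder's inequality,
$$\mathbb E\Delta_n^2\le\mathbb E[\Delta_nT_n]+\|\Delta_n\|_4\|R_n\|_1^{1/2}\|R_n\|_2^{1/2}\le I(s)+C\sqrt\varepsilon+o(1).$$
Together with (8), this proves the limit.

The first bound in (9) now follows from (7). The second follows from $I(s)-b(f,s)=\lim\mathbb E[\Delta_nR_n]$. ∎

## 5. Proof of Theorem 1

For bounded $s:M\to\mathbb C$, put
$$\Lambda_n(s)=\exp\Big(-v^{-1/2}\int_{H_n}s\,d\nu\Big)\prod_{x\in\eta\cap H_n}\big(1+v^{-1/2}s(x)\big),\qquad L_n(s)=\mathbb E[\Lambda_n(s)\mid X_W].$$
If $1+s/\sqrt v\ge0$, these are the complete and observed likelihood ratios of $(1+s/\sqrt v)Q$ against $Q$.

We compute $L_n$ with a regular conditional distribution. Under it, $\eta(H_n)$ almost surely has all exponential moments. Hence $L_n$ is entire along every complex line.

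The Poisson product formula $\mathbb E\prod_{x\in\eta}\varphi(x)=\exp\int(\varphi-1)\,d\nu$ and Jensen's inequality give
$$\mathbb E|L_n(s)|^2\le e^{\|s\|_*^2},\qquad \mathbb Ee^{\Delta_n(s)}\le\exp\big(e^{\|s\|_\infty}\|s\|_*^2\big),\qquad\mathbb E\Lambda_n(s)^{-1}\le e^{\|s\|_*^2}. \tag{11}$$
These hold for complex, real and nonnegative bounded $s$, respectively.

### Step 1: increasing directions

Let $s\ge0$ be bounded, and let $f$ be an $\varepsilon$-optimal function of $X_B$. Abbreviate $\Delta_n=\Delta_n(s)$, $T_n=T_n(f)$ and $b=b(f,s)$.

For $t\in[0,1]$, let $\eta'$ be an independent Poisson process with intensity $ts\nu/\sqrt v$. Let $X'$ be its superposition and put $X^t=X\oplus X'$. The law of $X^t_W$ has density $L_n(ts)$ with respect to $P^n_Q$. Regard
$$\ell_t=\partial_t\log L_n(ts)$$
as a function of the observation.

For bounded $G$ and $u\ge0$, superposition of Poisson processes gives
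$$\mathbb E\big[G(X_W)L_n((t+u)s)\big]=\mathbb E\big[G(X^t_W)\Lambda_n(us)\big],$$
where $\Lambda_n(us)$ is computed from $\eta$ alone. Differentiate at $u=0$:
$$\mathbb E[(G\ell_t)(X^t_W)]=\mathbb E[G(X^t_W)S_n(s)]=\mathbb E[G(X^t_W)\Delta_n].$$
The last equality holds because $X_W^t$ is a function of $(X_W,\eta')$. We have obtained the Stam–Blachman identity
$$\ell_t(X^t_W)=\mathbb E[\Delta_n\mid X^t_W]. \tag{12}$$

Let $T_n^t$ be the statistic $T_n$ evaluated at $X^t_W$, with unchanged centring. We claim that
$$\sup_{0\le t\le1}\|T_n^t-T_n-tb\|_2\to0. \tag{13}$$
Write $T_n^t-T_n=v^{-1/2}\sum_{z\in W^\circ}e_z$, where $e_z=f_z(X^t)-f_z(X)$. The variable $e_0$ vanishes unless $\eta'$ has a point in $H(B)$, an event of probability $O(v^{-1/2})$. We can also apply (4) to the pair $(\eta,\eta')$, viewed as one Poisson process. Together these give
$$|\operatorname{Cov}(e_0,e_z)|\le C_f\min\big\{v^{-1/2},\ \nu(H(B)\cap H(B+z))\big\}.$$
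The second entry sums over $z$ to $\int|B-A|^2dQ<\infty$. By dominated convergence, $\operatorname{Var}(T_n^t-T_n)\to0$ uniformly in $t$. For the mean, (12) and (6) give
$$\partial_t\mathbb ET_n^t=\mathbb E[T_n^t\Delta_n]=\mathbb E[T_n\Delta_n]+\operatorname{Cov}(T_n^t-T_n,\Delta_n)\to b,$$
again uniformly in $t$. This proves (13).

Since $T_n^t$ is a function of $X_W^t$, relations (12), (13) and (9) yield, uniformly in $t$,
$$\|\ell_t(X^t_W)-T_n^t+tb\|_2\le\|\Delta_n-T_n^t+tb\|_2\le\varepsilon+o(1).$$
We transfer this bound to the original law. For any function $Y$ of the observation, Cauchy–Schwarz and (11) give
$$\mathbb E|Y(X_W)|\le\|Y(X_W^t)\|_2\,\big(\mathbb E\Lambda_n(ts)^{-1}\big)^{1/2}\le C\|Y(X^t_W)\|_2.$$
Apply this to $Y=\ell_t-T_n+tb$ and integrate over $t\in[0,1]$:
$$\mathbb E|\log L_n(s)-T_n+b/2|\le C\varepsilon+o(1).$$
Here $C$ does not depend on $f$. Using (9) and letting $\varepsilon\to0$, we obtain
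$$\log L_n(s)-\Delta_n(s)+\tfrac12I(s)\to0\quad\text{in }L^1. \tag{14}$$

### Step 2: analytic continuation

Let $s$ be bounded and real. The map $\zeta\mapsto I(s+\zeta)$ is a polynomial on $\mathbb R$, which we extend to $\mathbb C$. Define
$$F_n(\zeta)=L_n(s+\zeta)-\exp\big\{\Delta_n(s)+\zeta\Delta_n(1)-\tfrac12I(s+\zeta)\big\}.$$
By (11), $F_n(\zeta)$ is bounded in $L^2$, uniformly in $n$ and locally uniformly in $\zeta$. By Fubini's and Morera's theorems, the functions
$$\phi_n(\zeta)=\mathbb E\big[F_n(\zeta)\operatorname{sign}F_n(0)\big]$$
are entire. They are also locally uniformly bounded.

For real $\zeta\ge\|s\|_\infty$, the direction $s+\zeta$ is nonnegative. Then (14) and uniform integrability give $\phi_n(\zeta)\to0$. By Montel's theorem and the identity theorem, $\phi_n\to0$ on all of $\mathbb C$. At $\zeta=0$ this reads
$$\mathbb E\big|L_n(s)-e^{\Delta_n(s)-I(s)/2}\big|\to0. \tag{15}$$

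Since $\mathbb EL_n(ts)=1$, (15) gives $\mathbb Ee^{t\Delta_n(s)}\to e^{t^2I(s)/2}$ for every real $t$. Hence $\Delta_n(s)\Rightarrow N(0,I(s))$.

### Step 3: general sequences

Let $Q_n$ satisfy (1), and let $s'$ be bounded. Poisson laws with finite intensities $\mu,\mu'$ have Hellinger affinity $\exp\{-\frac12\int(\sqrt{d\mu}-\sqrt{d\mu'})^2\}$. Their $L^1$ distance is therefore at most $2\{\int(\sqrt{d\mu}-\sqrt{d\mu'})^2\}^{1/2}$.

Apply this on $H_n$ to the intensities given by $Q_n$ and $(1+s'/\sqrt v)Q$. Passing to $X_W$ cannot increase the distance, so
$$\limsup_n\mathbb E\Big|\frac{dP^n_{Q_n}}{dP^n_Q}-L_n(s')\Big|\le\|s-s'\|_*.$$
Also $\|\Delta_n(s)-\Delta_n(s')\|_2\le\|s-s'\|_*$, and $I$ is continuous. Letting $s'\to s$ extends the central limit theorem to $s$. By (15), it also shows that
$$\frac{dP^n_{Q_n}}{dP^n_Q}-e^{\Delta_n(s)-I(s)/2}\to0\quad\text{in probability}.$$
The sequence $\Delta_n(s)$ is tight, so we may take logarithms. ∎

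## 6. Proof of Theorem 2

We follow the scheme of Ibragimov and Has'minskii [IH, Chapter I].

### Smoothness

By (R), the map $\theta\mapsto\sqrt{q_\theta}$ is Lipschitz into $L^2(|A|\lambda)$. Hence $Q_\theta$ is continuous in total variation. The derivative $\frac12s_\theta\sqrt{q_\theta}$ is pointwise continuous, and for measurable $K\subset M$,
$$\int_K|A||s_\theta|^2dQ_\theta\le C\,Q_\theta(K)^{1/2}.$$
By Vitali's convergence theorem, the derivative is continuous in $L^2(|A|\lambda)$. So $\theta\mapsto\sqrt{q_\theta}$ is $C^1$ in that space, and (1) holds for $Q_n=Q_{\theta_0+u/\sqrt v}$ with $s=u\cdot s_{\theta_0}$.

For a Poisson process with finite intensity $\mu$ on $H(B)$,
$$\mathbb EF=e^{-\mu(H(B))}\sum_{j\ge0}\frac1{j!}\int F(\delta_{x_1}+\dots+\delta_{x_j})\,d\mu^{\otimes j}.$$
For bounded $F$, this is a smooth function of $\mu$ in total variation, with derivative $\dot\mu\mapsto\int\mathbb E[D_xF]\,d\dot\mu$. Thus, for local $f$, the map $\theta\mapsto\mathbb E_\theta f$ is $C^1$, with gradient $b(f,s_{\theta_0})$ at $\theta_0$.

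### Increments of the likelihood

For $u\in U_n=\sqrt v(\Theta-\theta_0)$, put $\theta=\theta_0+u/\sqrt v$. Let $\widetilde Z_n(u)$ be the complete likelihood ratio of $\theta$ against $\theta_0$ on $H_n$. The observed ratio is $Z_n(u)=\mathbb E[\widetilde Z_n(u)\mid X_W]$. We have
$$\nabla_u\log\widetilde Z_n(u)=v^{-1/2}\int_{H_n}s_\theta\,d(\eta-\nu_\theta).$$
Under $\theta$, each coordinate is centred and its $j$th cumulant is at most $v^{1-j/2}\int|A||s_\theta|^jdQ_\theta$ in absolute value. So all its moments are bounded, and $\|\nabla_u\widetilde Z_n^{1/k}\|_k\le C_k$ under $\theta_0$.

Now $Z_n^{1/k}$ is the conditional $L^k$ norm of $\widetilde Z_n^{1/k}$. The conditional Minkowski inequality gives
$$\mathbb E|Z_n(u)^{1/k}-Z_n(u')^{1/k}|^k\le C_k|u-u'|^k. \tag{16}$$
Take $k=p+1$. Kolmogorov's criterion provides a continuous version of $Z_n$ and shows that it is tight on compact sets. Theorem 1 then gives, for every $R$,
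$$\sup_{|u|\le R}\big|\log Z_n(u)-u\cdot\Delta_n+\tfrac12u^\top Ju\big|\to0\quad\text{in probability}. \tag{17}$$

### Separation

Since $J$ is nonsingular, the vectors $b(f,s_{\theta_0})$, with $f$ local, span $\mathbb R^p$. Choose $p$ local functions for which these vectors are linearly independent. Their means separate $\theta$ from $\theta_0$ at a linear rate near $\theta_0$.

Away from $\theta_0$, identifiability and compactness provide finitely many further separating functions. We obtain a vector $\mathbf f$ of local functions and $c>0$ such that
$$|\mathbb E_\theta\mathbf f-\mathbb E_{\theta_0}\mathbf f|\ge c|\theta-\theta_0|\quad\text{on }\Theta. \tag{18}$$

Let $f$ be a coordinate of $\mathbf f$, and let $F$ be $T_n(f)$ centred under $\theta$. Then $|D_xF|\le g(x)$, where
$$g(x)=2\|f\|_\infty v^{-1/2}\,\#\{z\in W^\circ:x\in H(B+z)\}.$$
We have $g(y,m)\le Cv^{-1/2}|A(m)|$ and $\sum_yg(y,m)\le Cv^{1/2}|A(m)|$. Hence $\int g^jd\nu_\theta\le C_j$ for $j\ge2$. For even $k$, apply (3) to $F$ and $F^{k-1}$:
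$$\mathbb E_\theta F^k\le\sum_{j=1}^{k-1}\binom{k-1}{j}\,\mathbb E_\theta|F|^{k-1-j}\int g^{j+1}d\nu_\theta .$$
By induction, all moments of $F$ are bounded uniformly in $n$ and $\theta$.

Let $\mathcal E$ be the event that the average of $\mathbf f_z$ over $W^\circ$ differs from $\mathbb E_{\theta_0}\mathbf f$ by at least $\frac c2|\theta-\theta_0|$. By Cauchy–Schwarz, (18) and Markov's inequality, for all large $n$ and every $K$,
$$\mathbb EZ_n(u)^{1/2}\le P_{\theta_0}(\mathcal E)^{1/2}+P_\theta(\mathcal E^c)^{1/2}\le C_K|u|^{-K}. \tag{19}$$

### Tails

Use the maximum norm on $\mathbb R^p$. Fix $N\ge1$ and $R\ge1$, and put $k=p+1$ and $\delta=R^{-2N-p}$. Write $\{u\in U_n:R\le|u|\le2R\}$ as a union of $O((R/\delta)^p)$ boxes with sides at most $\delta$, and choose a point in each.

By (16) and chaining, the oscillation of $Z_n^{1/k}$ on one box has $k$th moment at most $C\delta^k$. If $Z_n\ge R^{-N}$ somewhere in a box, then either this oscillation or the value of $Z_n^{1/k}$ at the chosen point is at least $\frac12R^{-N/k}$. With $K$ large in (19), we get
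$$P\Big(\sup_{R\le|u|\le2R}Z_n(u)\ge R^{-N}\Big)\le C(R/\delta)^p\big(R^N\delta^k+R^{N/2-K}\big)\le C_NR^{-N}. \tag{20}$$

### Conclusion

(a) Put $\hat u_n=\sqrt v(\hat\theta_n-\theta_0)$. Since $Z_n(\hat u_n)\ge Z_n(0)=1$, summing (20) over dyadic shells gives $P(|\hat u_n|\ge R)\le C_NR^{-N}$. Then (17) gives $\hat u_n=J^{-1}\Delta_n+o_P(1)$, and the tail bound gives convergence of moments. Regularity follows from Le Cam's third lemma. The last assertion is Hájek's convolution theorem for LAN families [IH, Chapter II].

(b) The constrained maximizer is also $O_P(1)$ in the variable $u$, by the same argument. On compact sets, the rescaled null hypothesis converges to $\ker\Psi'(\theta_0)$. By (17), the statistic is asymptotically the squared $J$-distance from $J^{-1}\Delta_n$ to this subspace, which has codimension $r$. Its limit law is therefore $\chi_r^2$.

(c) Let $\pi$ be the prior density. Use (17) on compact sets, and (20) with $N>p+2$ on dyadic shells. This gives
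$$\int(1+|u|^2)\Big|1_{U_n}(u)Z_n(u)\frac{\pi(\theta_0+u/\sqrt v)}{\pi(\theta_0)}-e^{u\cdot\Delta_n-u^\top Ju/2}\Big|\,du\to0$$
in probability. Normalize, and recentre using (a). ∎

## 7. Proof of Theorem 3

**Lemma 6.** Suppose $(\operatorname{diam}W_n)^d=O(v_n)$. Let each mark describe a tree in $\mathbb R^d$ with $N$ edges, rooted in cell $0$, and let $A(m)$ be the set of cells containing its vertices. Assume that $N$ has all moments under $Q$. Assume also that, given the combinatorial tree, the edge lengths are independent and exceed $r$ with probability at most $Cr^{-\epsilon}$, for some $\epsilon>0$. Then (C) holds.

*Proof.* We have $|A|\le N+1$. Put $L=v^{1/d}$ and fix an integer $j$ with $\epsilon(j+1)\ge4d$.

Suppose that $N\le\sqrt L$ and that at most $j$ edges are longer than $\sqrt L$. Deleting these edges leaves at most $j+1$ pieces, each of diameter at most $L$. Hence $w_n\le a$ for a constant $a$.

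The remaining marks have mass at most
$$Q(N>\sqrt L)+CL^{-\epsilon(j+1)/2}\int N^{j+1}dQ=O(v^{-2}).$$
By Cauchy–Schwarz, $v\int_{\{w_n>a\}}w_n^2\,dQ\le v\,(\int|A|^4dQ)^{1/2}\,Q(w_n>a)^{1/2}=O(1)$. ∎

For point processes, hiding the clusters cannot destroy identifiability or make the information singular. Call $\psi$ a *cluster statistic* if it is a bounded measurable function of a finite pattern, is invariant under integer translations, and vanishes on the empty pattern. Part (a) below is the classical uniqueness of the Lévy measure of an infinitely divisible point process.

**Lemma 7.** In the point process setting, let $\psi$ be a cluster statistic.

(a) If $Q$ and $Q'$ give the same law of $X$, then $\int\psi(\gamma_m)\,dQ=\int\psi(\gamma_m)\,dQ'$.

(b) If $I(s)=0$, then $\int\psi(\gamma_m)\,s(m)\,dQ=0$.

*Proof.* For $x=(z,m)$, let $\gamma_x$ be $\gamma_m$ translated by $z$. Let $\varphi\ge0$ have bounded support, and put $f=e^{-X(\varphi)}$. Then
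$$-\log\mathbb Ef=\int(1-e^{-\gamma_x(\varphi)})\,d\nu,\qquad b(f,s)=-\mathbb Ef\int(1-e^{-\gamma_x(\varphi)})\,s\,d\nu .$$
Let $\tau=\nu-\nu'$ in case (a), and $\tau=s\nu$ in case (b). In both cases $\int(1-e^{-\gamma_x(\varphi)})\,d\tau=0$ for all $\varphi$.

Fix a finite $B$. By uniqueness of Laplace functionals, the image of $\tau|_{H(B)}$ under $x\mapsto\gamma_x|_B$ is concentrated on the empty pattern. Put $\psi_0(\gamma)=\psi(\gamma)$ if the lexicographically first cell occupied by $\gamma$ is $0$, and $\psi_0(\gamma)=0$ otherwise. Then $\int\psi_0(\gamma_x|_B)\,d\tau=0$.

The integrand is bounded and vanishes off $H(\{0\})$. Letting $B\uparrow\mathbb Z^d$ gives $\int\psi_0(\gamma_x)\,d\tau=0$. Exactly one translate of each nonempty cluster has first cell $0$, so this is the assertion. ∎

### Conditions (C) and (R)

Models 1–3 have the tree structure of Lemma 6. For Hawkes processes this is the Hawkes–Oakes representation [HO] by subcritical Galton–Watson trees with Poisson$(\sigma)$ offspring and exponential delays. Binning moves each point to the left end of its cell. Independent components are combined by taking the disjoint union of their mark spaces. Tree sizes have all moments, uniformly on $\Theta$.

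In model 4, take $\mathsf V$ to be the compact subsets of $[0,1]^d$, with $\oplus=\cup$. A ball of radius $\varrho$ meets at most $(2\varrho+2)^d$ cells, and $w_n$ is bounded on $\{\varrho\le v^{1/d}\}$. Since $\varrho$ has all moments, the last line of the proof of Lemma 6 gives (C).

In every model, $q_\theta$ is a product of an intensity, Poisson probabilities, and displacement or radius densities. Its support does not depend on $\theta$. The score is a sum of $O(N+1)$ terms, with $N=0$ for a ball. Each term is bounded by a constant times one of the following:

- one plus an offspring number;
- $1+|x|^2$, for a Gaussian displacement $x$;
- $1$, for a Cauchy displacement;
- $1+x+|\log x|$, for a gamma or exponential variable $x$.

All of these have moments of every order, uniformly on $\Theta$. This proves (R).

### Condition (I)

For models 1–3, Lemma 7 reduces (I) to showing that $\theta\mapsto(\int\psi\,dQ_\theta)_\psi$ is injective with injective derivative.

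*Model 1.* Clusters with $j\ge1$ points have mass $\kappa e^{-\sigma}\sigma^j/j!+\beta1_{\{j=1\}}$. The cases $j=2,3$ give $\sigma$ and $\kappa$, and then $j=1$ gives $\beta$. Among two-point clusters $\{x,x'\}$, the mean of $\cos(\xi\cdot(x-x'))$ is $e^{-\omega^2|\xi|^2}$ in the Gaussian case and $e^{-2\omega|\xi|}$ in the Cauchy case. This gives $\omega$. All these inversions are smooth.

*Model 2.* Clusters with one, two and three points have masses
$$\beta+\kappa e^{-\sigma},\qquad\kappa\sigma e^{-2\sigma},\qquad\tfrac32\kappa\sigma^2e^{-3\sigma}.$$
The ratio of the third to the second is $\frac32\sigma e^{-\sigma}$, which has positive derivative on $(0,1)$. So $\sigma$, $\kappa$ and $\beta$ are recovered smoothly. The fraction of two-point clusters that lie in a single cell is $\int_0^1(1-e^{-lu})\,du$, which has positive derivative in $l$. Binning changes none of these statistics.

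*Model 3.* Clusters containing both types come only from the signal. Those with $(n_1,n_2)$ points, where $n_1,n_2\ge1$, have mass
$$\kappa e^{-\sigma_1-\sigma_2}\frac{\sigma_1^{n_1}\sigma_2^{n_2}}{n_1!\,n_2!}.$$
The cases $(1,1)$, $(2,1)$ and $(1,2)$ give $\kappa,\sigma_1,\sigma_2$ smoothly.

Among clusters with two points $x,x'$ of type $i$ and one point of the other type, the mean of $\cos(\xi(x-x'))$ is $(1+\xi^2/l_i^2)^{-\alpha_i}$. Its decay exponent in $\xi$ determines $\alpha_i$, and then $l_i$ is determined. The two partial derivatives of its logarithm are linearly independent functions of $\xi$: one is unbounded, and the other is bounded and nonzero.

Finally, subtract the signal's contribution from the statistics of single-type clusters. What remains is the noise. Poisson noise is identified by the mass of one-point clusters, and noise with a Hawkes part is treated as in model 2.

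*Model 4.* Let $f_t$ be the indicator that the union misses the ball of radius $t$ about the origin. With $c_d$ the volume of the unit ball,
$$-\log\mathbb E_\theta f_t=\kappa c_d\,\mathbb E(\varrho+t)^d.$$
The coefficients of $t^d,t^{d-1},t^{d-2}$ give $\kappa$, $\kappa\alpha/l$ and $\kappa\alpha(\alpha+1)/l^2$, and these determine $\theta$ smoothly. If $h^\top Jh=0$, then $h\cdot\nabla_\theta\mathbb E_\theta f_t=b(f_t,h\cdot s_{\theta_0})=0$ at $\theta_0$ for all $t$. Hence $h=0$. ∎

## 8. Scope

**Windows that are not unions of cells.** Suppose the observed $\sigma$-field $\mathcal F_n$ lies between $\sigma(X_{W_n'})$ and $\sigma(X_{W_n})$, where $W_n'\subset W_n$ and $|W_n'|/v_n\to1$. Dilations of a convex body are an example. Use $W_n'$ in the definition of $W^\circ$. Then $T_n(f)$ is $\mathcal F_n$-measurable, so (9) gives $\|\Delta_n-\mathbb E[\Delta_n\mid\mathcal F_n]\|_2\to0$. Conditioning on $\mathcal F_n$ and using (11) therefore preserves (15). Step 3 and Section 6 apply unchanged, so all three theorems hold for such windows.

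**What is not proved.** Theorem 2 needs a parametric model for the noise, whereas the estimator of [SY] does not. Condition (R) excludes parameters that move the support of the displacement law, such as the radius of a Matérn cluster process or a shift of a gamma kernel. The matrix $J$ is given by a variational formula and is estimated consistently through Theorem 2(c), but we give no closed form for it and no bound on the cost of computing the MLE.

## References

- [BCMS] A. Bonnet, F. Cheysson, M. Martinez Herrera, M. Sangnier. Spectral analysis for noisy Hawkes processes inference. arXiv:2405.12581.
- [Bl] N. Blachman. The convolution inequality for entropy powers. *IEEE Trans. Inform. Theory* 11 (1965).
- [BRR] P. Bickel, Y. Ritov, T. Rydén. Asymptotic normality of the maximum-likelihood estimator for general hidden Markov models. *Ann. Statist.* 26 (1998).
- [CKS] F. Chen, J. Kwan, T. Stindl. Estimating the Hawkes process from a discretely observed sample path. arXiv:2401.11075.
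- [CL] F. Cheysson, G. Lang. Spectral estimation of Hawkes processes from count data. *Ann. Statist.* 50 (2022).
- [DR] M. Duverger, J. Rousseau. The Bernstein–von Mises theorem and efficiency for semiparametric inference in multivariate Hawkes processes. arXiv:2603.23655.
- [G] Y. Guan. A composite likelihood approach in fitting spatial point process models. *J. Amer. Statist. Assoc.* 101 (2006).
- [HO] A. Hawkes, D. Oakes. A cluster process representation of a self-exciting process. *J. Appl. Probab.* 11 (1974).
- [HS] C. Hong, C. Shelton. Deep Neyman–Scott processes. *AISTATS* (2022).
- [IH] I. Ibragimov, R. Has'minskii. *Statistical Estimation: Asymptotic Theory.* Springer, 1981.
- [LL] F. Liese, U. Lorz. Contiguity and LAN-property of sequences of Poisson processes. *Kybernetika* 35 (1999).
- [LP] G. Last, M. Penrose. *Lectures on the Poisson Process.* Cambridge University Press, 2017.
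- [LY] L. Le Cam, G. Yang. On the preservation of local asymptotic normality under information loss. *Ann. Statist.* 16 (1988).
- [MB] M. Madiman, A. Barron. Generalized entropy power inequalities and monotonicity properties of information. *IEEE Trans. Inform. Theory* 53 (2007).
- [MS] I. Molchanov, D. Stoyan. Asymptotic properties of estimators for parameters of the Boolean model. *Adv. Appl. Probab.* 26 (1994).
- [MW] J. Møller, R. Waagepetersen. *Statistical Inference and Simulation for Spatial Point Processes.* Chapman & Hall/CRC, 2004.
- [NS] R. Nickl, J. Söhl. Bernstein–von Mises theorems for statistical inverse problems II: compound Poisson processes. arXiv:1709.07752.
- [O] Y. Ogata. The asymptotic behaviour of maximum likelihood estimators for stationary point processes. *Ann. Inst. Statist. Math.* 30 (1978).
- [PJ] M. Prokešová, E. B. V. Jensen. Asymptotic Palm likelihood theory for stationary point processes. *Ann. Inst. Statist. Math.* 65 (2013).
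- [RvH] P. Rebeschini, R. van Handel. Phase transitions in nonlinear filtering. arXiv:1401.6450.
- [SHK] T. Shiotani, T. Hayashi, Y. Koike. On lead-lag estimation of non-synchronously observed point processes. arXiv:2601.01871.
- [St] A. Stam. Some inequalities satisfied by the quantities of information of Fisher and Shannon. *Information and Control* 2 (1959).
- [SY] T. Shiotani, N. Yoshida. Statistical inference for highly correlated stationary point processes and noisy bivariate Neyman–Scott processes. arXiv:2410.05732.
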